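\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newcommand{\scl}{\operatorname{scl}}
\newcommand{\G}{\Gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\yp}{{\mathbb H}^3}
\newcommand{\PP}{\mathcal P}
\newcommand{\preu}{\noindent{\sl Proof:~}}
\newcommand{\bull}{~$\diamond$\medskip}

\begin{document}
\title{Irrational stable commutator length\\ in 3-manifold groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

By theorems of W.~Thurston \cite{thu} and D.~Gabai \cite{gab}, the Gromov norm on the second homology of a compact oriented 3-manifold is rational on rational classes. Stable commutator length is the relative version of this norm: it measures the least complexity of a surface bounding a multiple of a given loop. D.~Calegari proved in \cite{cal} that it is rational in free groups, that is for loops in handlebodies, and proposed to look for a theory containing both results. The natural candidate is that stable commutator length should be rational in every 3-manifold group. As far as we know, this question has remained open.

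We show that the answer is negative. {\it The group of the figure-eight knot contains an element whose stable commutator length is irrational, and so do the groups of infinitely many closed hyperbolic 3-manifolds.} The first example also answers the same question for one-relator groups and for free-by-cyclic groups.

A heuristic guide is the way F.~Labourie builds random surfaces in \cite{lab}. He prescribes a measure on finite configurations, which he calls a {\it measured configuration data}, and glues configurations along a tree. Agreement of marginals is the only condition, since no vertex lies in the interior of the surface. We apply the analogous fatgraph construction to surfaces bounding a fixed loop, with configurations of unbounded size. The loop fixes a marginal, and we minimise over all measures having this marginal. For a suitable loop, the optimal measure gives positive mass to infinite configurations, which follow the leaves of a pseudo-Anosov foliation. The frequencies of these leaves are irrational, and so is the minimum.

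Here is the plan of the article.
\begin{itemize}
\item[\bf\ref{back}.] {\bf Stable commutator length.} We fix definitions and recall three standard facts.
\item[\bf\ref{resu}.] {\bf Irrational values.} We review what is known, state theorems \ref{main} and \ref{second}, and outline the proof.
\item[\bf\ref{model}.] {\bf A combinatorial model.} Measures on the cycles of a labelled graph produce surfaces. Conversely, after a generic choice, every surface comes from such cycles up to a controlled error.
\item[\bf\ref{fibre}.] {\bf Configuration data and the fibre of a hyperbolic 3-manifold.} We study {\it positive words} in the fibre, and construct a quasimorphism which measures how far they are from being leaves.
\item[\bf\ref{prices}.] {\bf Euler characteristic and configuration data.} We describe the graph we use and prove a sharp lower bound.
\item[\bf\ref{conclu}.] {\bf Conclusion.} We exhibit measures which approach this bound, and obtain the two theorems.
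\end{itemize}

\section{Stable commutator length}\label{back}

This material can be found in section 2 of \cite{cal} and in chapter 2 of \cite{book}.

\subsection{Chains and surfaces}

Let $G$ be a group and $g\in[G,G]$. Let ${\rm cl}(g)$ be the least number of commutators whose product is $g$. The {\it stable commutator length} of $g$ is $\scl(g)=\lim{\rm cl}(g^n)/n$.

A {\it chain} is a finite real linear combination of elements of $G$. It is {\it null-homologous} if it vanishes in $H_1(G;\R)$. A {\it surface in $G$} is a compact oriented surface $S$ without closed components, together with a map to a $K(G,1)$. Its boundary is a sum of conjugacy classes. We write $\chi_-(S)$ for the sum of $\max(0,-\chi)$ over the components of $S$.

A {\it homogeneous quasimorphism} is a function $q:G\to\R$ such that $q(g^n)=nq(g)$ for $n\in\Z$, and whose {\it defect} $\sup|q(gh)-q(g)-q(h)|$ is finite. It is invariant under conjugation, and we extend it linearly to chains.

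\subsection{Facts}\label{facts}

\begin{itemize}
\item[$(a)$] The function $\scl$ extends to a seminorm on null-homologous chains. It does not change if a term is replaced by a conjugate, or $g^n$ by $ng$.
\item[$(b)$] If $c=g_1+\dots+g_r$ is null-homologous, then $\scl(c)=\inf\chi_-(S)/2n$. The infimum is over all $n\geq1$ and all surfaces whose boundary components are positive powers of the $g_i$, with total degree $n$ over each $g_i$.
\item[$(c)$] If $q$ is a homogeneous quasimorphism of defect $\delta$, then $|q(\partial S)|\leq\delta\,\chi_-(S)$. This is the easy half of Bavard's duality \cite{bav}.
\end{itemize}

One says $\scl$ is {\it piecewise rational linear} if, on every finite dimensional rational space of null-homologous chains, it is the maximum of finitely many rational linear forms.

\section{Irrational values}\label{resu}

\subsection{Known examples}

M.~Gromov asked in \cite[6.C$_2$]{gro} whether $\scl$ is rational in finitely presented groups. The following results are the closest to ours.
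\begin{itemize}
\item[-] {\it Free groups.} Here $\scl$ is piecewise rational linear, as it is in the groups of noncompact Seifert fibred 3-manifolds \cite{cal}.
\item[-] {\it Graphs of groups.} L.~Chen \cite{chen} proved rationality for a large class of them, which includes the Baumslag--Solitar groups.
\item[-] {\it Groups of homeomorphisms of the line.} D.~Zhuang \cite{zhu} answered Gromov's question by finding transcendental values in lifts of Stein--Thompson groups. F.~Fournier-Facio and Y.~Lodha \cite{ffl} found quadratic irrational values in a group of the same kind. In these groups $\scl$ is half the absolute value of a rotation number.
\end{itemize}
The last computations are possible because the space of homogeneous quasimorphisms is one dimensional. For a hyperbolic 3-manifold group this space has infinite dimension.

\subsection{Main theorem}

Let $\Sigma$ be a closed oriented surface with finitely many points removed, possibly none, and with $\chi(\Sigma)<0$. We call a pseudo-Anosov homeomorphism $f$ of $\Sigma$ {\it orientable} if its invariant foliations have orientations preserved by $f$. Equivalently, $\Sigma$ has a translation structure in which $f$ is affine, with derivative $(x,y)\mapsto(\lambda x,\lambda^{-1}y)$. The number $\lambda>1$ is the {\it stretch factor}. The mapping torus of $f$ is a hyperbolic 3-manifold of finite volume \cite{otal}. Recall that an algebraic integer $\lambda>1$ is a {\it Pisot number} if its other conjugates have modulus less than 1.

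\begin{theorem}\label{main}
Let $G$ be the fundamental group of the mapping torus of an orientable pseudo-Anosov homeomorphism, whose stretch factor $\lambda$ is a Pisot number. Then there exists $g\in[G,G]$ such that
$$\scl(g)\in\Q(\lambda)\setminus\Q .$$
\end{theorem}

Without the arithmetic hypothesis we have the following statement.

\begin{theorem}\label{second}
Let $G$ be the fundamental group of the mapping torus of any orientable pseudo-Anosov homeomorphism. Then $\scl$ is not piecewise rational linear on $G$.
\end{theorem}

\subsection{First consequences}

\begin{coro}
\begin{itemize}
\item[$(i)$] On the group of the figure-eight knot, $\scl$ takes a value in $\Q(\sqrt5)\setminus\Q$. In particular it can be irrational in a one-relator group, and in a free-by-cyclic group.
\item[$(ii)$] Every real quadratic field is generated by a value of $\scl$ in the group of a closed hyperbolic 3-manifold.
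\item[$(iii)$] The values of $\scl$ in closed hyperbolic 3-manifold groups include algebraic numbers of every prime degree.
\end{itemize}
\end{coro}

\preu The complement of the figure-eight knot is the punctured torus bundle with monodromy $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and the group of a two-bridge knot has one relator. This gives $(i)$.

A real quadratic field contains a unit $\lambda>1$ of norm 1. It is a Pisot number, and an eigenvalue of a linear automorphism of the torus. A power of this automorphism lifts to a double cover branched over two periodic points. Powers of Pisot numbers are Pisot numbers, so we get $(ii)$.

For $d\geq3$, P.~Arnoux and J.-C.~Yoccoz \cite{ay} construct a pseudo-Anosov homeomorphism of a closed surface, with orientable foliations, whose stretch factor is the Pisot number of degree $d$ defined by $\lambda^d=\lambda^{d-1}+\dots+1$. We apply the theorem to a power of it, with $d$ prime.\bull

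For the elements we obtain, no surface realises the infimum in \ref{facts}$(b)$.

\subsection{Strategy of proof}

This paragraph is only a guide. The horizontal foliation of $\Sigma$ provides finitely many loops $s_1,\dots,s_m$, on which the monodromy acts as a substitution $\phi$. The word $\phi^k(w)$ has length about $\lambda^k$, but it is conjugate to $w$ in $G$. Hence a large supply of the $s_i$ can be filled at negligible cost, provided their proportions are close to the Perron eigenvector $\nu$ of $\phi$. A quasimorphism shows that moving away from $\nu$, in a direction contracted by $\phi$, has a cost which is at least linear. In the Pisot case, the cost therefore has a corner along the irrational ray spanned by $\nu$.

We then design a loop $g$ whose fillings may change the proportions of the $s_i$ for a very small rational price. The best fillings use this freedom until they reach the corner, and the amount they pay is irrational.

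Several ingredients are classical. For finitely supported measures, our gluing is the fatgraph construction of M.~Culler \cite{cul}, which also underlies \cite{cal}. Our generic elements are the small cancellation words of A.~Olshanskii \cite{ols}. The idea that generic substitutions should preserve $\scl$ comes from D.~Calegari and A.~Walker \cite{cw}. Our quasimorphism is of the counting type introduced by R.~Brooks \cite{bro}, and counts nested half-spaces as in \cite{fft}. Lemma \ref{bounded} goes back to G.~Rauzy \cite{rau}. Finally, the growth of $\phi^k(w)$ was used in \cite{gks} for a related purpose, namely to show that the word problem of $G$ is not multiple context-free.

\subsection{Comments and questions}

\subsubsection{The limiting random surface}
The measures $\mu_k$ of section \ref{conclu} define shift invariant measures on bi-infinite paths. Their limit has finitely many periodic components, and one component carried by the substitution subshift. The random surface glued from this limit, in the manner of \cite{lab}, should be thought of as replacing the missing extremal surface. Our proofs only use the $\mu_k$.

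\subsubsection{Other 3-manifolds}
We do not know whether every hyperbolic 3-manifold group of finite covolume has an irrational value of $\scl$, nor whether transcendental values occur. We use orientability to prevent positive words from cancelling each other, and the Pisot condition to obtain a corner.

\section{A combinatorial model}\label{model}

In this section $G$ is a group and $t\in G$ is an element of infinite order.

\subsection{Configuration data}

A {\it configuration data} is a finite oriented graph $D$, with a {\it label} $s_e\in G$ on each edge $e$. Paths always follow the orientation. The label $[\gamma]$ of a path is the product of the labels of its edges. A {\it cycle} is a nonempty closed path, not necessarily simple. It is {\it trivial} if its label is 1.

A {\it flow} is a family $v=(v_e)$ of nonnegative integers such that, at each vertex, the incoming and outgoing sums agree. We write $|v|=\sum v_e$. A {\it measured configuration data} consists of $D$ and a finitely supported measure $\mu$ on cycles, with rational weights. Its {\it marginal} assigns to $e$ the integral with respect to $\mu$ of the number of passages through $e$.

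\subsubsection{Blocks}
Choose an element $\xi_p\in G$ for every vertex $p$, and one more element $\zeta\in G$. The symbols $\xi_p^{\pm1}$ and $\zeta^{\pm1}$ are called {\it letters}. The {\it block} of an edge $e$ going from $p$ to $p'$ is
$$\omega_e=\xi_p^{-1}\,s_e\,\xi_{p'}\;t\,\zeta\,t^{-2}\,\zeta^{-1}\,t .$$
A chain has {\it content} $v$ if it is a sum of nonempty products of blocks, in which $\omega_e$ occurs $v_e$ times altogether. A surface has content $v$ if its boundary is such a chain.

The boundary of such a surface is divided into {\it sides}, whose endpoints are mapped to the base point. The sides are alternately letters and {\it corners}, a corner being one of the factors $s_e$, $t$ or $t^{-2}$. There are $4|v|$ letters.

\subsubsection{The Whitehead graph}
Let $W$ be the graph whose vertices are the letters, with an edge from $\xi^{-1}$ to $\xi'$ labelled $s$ for each way a corner $s$ can stand between letters $\xi$ and $\xi'$ in a product of blocks. Then
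$$W=D\sqcup D_+\sqcup D_- .$$
Here $D$ is carried by the vertices $\xi_p$. The graph $D_+$ is carried by $\zeta$ and the $\xi_p^{-1}$, and all its labels are $t$. The graph $D_-$ is carried by $\zeta^{-1}$, and all its labels are $t^{-2}$. In particular $D_+$ and $D_-$ have no trivial cycles.

\subsection{From measures to surfaces}

\begin{proposition}\label{glue}
Let $c$ be a chain of content $v$, none of whose terms is trivial in $G$. Let $\mu$ be a measured configuration data with marginal $v$, and let $\mu_{\rm triv}$ be the mass it gives to trivial cycles. Assume $\sum\mu(\gamma)[\gamma]$ is null-homologous. Then so is $c$, and
$$\scl(c)\leq|v|-\tfrac12\,\mu_{\rm triv}+\scl\Big(\sum\mu(\gamma)[\gamma]\Big).$$
\end{proposition}

\preu Choose $n$ such that $n\mu$ is integral, and regard $n\mu$ as a family of cycles. Take $n$ copies of each loop of $c$, and thicken them to annuli. Since the marginal is $v$, there is a bijection between the passages of our cycles through $e$ and the corners $s_e$ on these loops.

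Suppose a passage through $e$ is followed, at the vertex $p$, by a passage through $e'$. We attach a strip, compatibly with the orientations, between the letter $\xi_p$ which follows the first corner and the letter $\xi_p^{-1}$ which precedes the second. We also attach a strip between the letters $\zeta$ and $\zeta^{-1}$ of each block. All strips are attached on the inner side of the annuli.

The resulting surface has Euler characteristic $-2n|v|$, and its outer boundary is $nc$. Its inner boundary, with reversed orientation, consists of the labels of the cycles of $n\mu$, and of powers of $t$ whose exponents add up to zero. Cap off the $n\mu_{\rm triv}$ trivial cycles with discs. Every component still has a term of $c$ in its boundary, so none is a disc or a sphere. By \ref{facts}$(a)$ and $(b)$,
$$\scl\Big(nc-n\sum\mu(\gamma)[\gamma]\Big)\leq\tfrac12\big(2n|v|-n\mu_{\rm triv}\big).$$
We conclude by the triangle inequality.\bull

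\subsection{From surfaces to cycles}

We now work in a cocompact lattice $\G$ of $PSL(2,\mathbb C)$, possibly with torsion. Fix a point $*\in\yp$. A subset $\PP\subset\G$ {\it avoids} a loxodromic element $h$ if, for every $r$, there is $n_0$ with the following property: for $p\in\PP$, $g\in\G$ and $n\geq n_0$, the segment $[*,p*]$ does not pass within distance $r$ of both $g*$ and $gh^n*$. This notion does not depend on $*$, and is preserved when finitely many elements are added to $\PP$.

Let $S$ be a surface of content $v$ in $\G$. A {\it strip} in $S$ is an embedded rectangle with two opposite sides which are letters $\xi$ and $\xi^{-1}$ of $\partial S$, the two others being proper arcs mapped to null-homotopic loops. Remove a maximal family of disjoint strips, and collapse their proper arcs to points. The components of what remains are the {\it pieces} of $S$.

The boundaries of the pieces contain all the corners and the remaining letters. Two corners which have become adjacent are consecutive edges of $W$. If $a(\Pi)$ denotes the number of letters on the piece $\Pi$, we have removed $2|v|-\frac12\sum a(\Pi)$ strips. Therefore
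\begin{equation}\label{euler}
-\chi(S)=2|v|-\sum_\Pi\Big(\chi(\Pi)+\tfrac12a(\Pi)\Big).
\end{equation}

Let $D_0$ be a subgraph of $D$. We call the edges of $D_0\sqcup D_+\sqcup D_-$ {\it plain}, and the other edges of $W$ {\it special}. Let $b(\Pi)$ be the number of special corners on $\Pi$.

\begin{proposition}\label{cut}
Assume the set formed by the labels of paths in $D_0$ and the powers of $t$ avoids some loxodromic element. Then, for every $K$, one can choose the $\xi_p$ and $\zeta$ in $\G$ so that every piece $\Pi$ of every surface, of any content, satisfies
$$K\,a(\Pi)\leq\chi_-(\Pi)+b(\Pi).$$
\end{proposition}

The rest of this section is devoted to the proof.

\subsubsection{Generic letters}

\begin{lemma}\label{generic}
Assume $\PP$ avoids $h$. For all $r$ and $M$, there exist $x_1,\dots,x_r\in\G$ and $L\geq M$ such that the segments $\sigma_i=[*,x_i*]$ have length at least $ML$, and every subsegment $\sigma\subset\sigma_i$ of length $L$ has the following properties:
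\begin{itemize}
\item[$(i)$] $\sigma$ is not in the 1-neighbourhood of $g[*,p*]$, for any $g\in\G$ and $p\in\PP$;
\item[$(ii)$] if $\sigma$ is in the 1-neighbourhood of $g\sigma_j$, then $j=i$ and $g=1$.
\end{itemize}
\end{lemma}

\preu Call {\it axes} the translates under $\G$ of the axis $\alpha$ of $h$. Since $\G$ is discrete, the $\rho$-neighbourhoods of two distinct axes meet in a set whose diameter is bounded in terms of $\rho$. Choose $u\in\G$ with $u\alpha\neq\alpha$, and set
$$x_i=\prod_{k=1}^{l}h^{n(li+k)}u .$$
All the exponents are distinct multiples of $n$. Below, $O(1)$ denotes quantities bounded independently of $n$ and $l$, for $n$ large.

The word $x_i$ describes a broken line made of long segments of axes, and each pair of consecutive axes is a translate of $(\alpha,u\alpha)$. For $n$ large, this line is a uniform quasigeodesic. Hence $\sigma_i$ is divided into $l$ {\it stretches}. The $k$-th has length $n(li+k)|h|+O(1)$, where $|h|$ is the translation length, and lies within $O(1)$ of an axis $\alpha_{i,k}$. Let $L$ be seven times the largest length of a stretch. The ratio of the length of $\sigma_i$ to $L$ is at least a constant times $l/r$. We fix $l$ so that this ratio exceeds $M$, and then take $n$ large.

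A subsegment $\sigma$ of length $L$ contains six consecutive stretches. Since $\PP$ avoids $h$, we obtain $(i)$.

In the situation of $(ii)$, a stretch of $\sigma$ and a stretch of $g\sigma_j$ which run together for more than some length $O(1)$ have the same axis. Consecutive axes are distinct, both on $\sigma_i$ and on $g\sigma_j$. It follows that each of the four middle stretches among the six agrees up to $O(1)$ with a stretch of $g\sigma_j$. Comparing lengths, we see that $j=i$ and that corresponding stretches have the same index. Thus $g$ preserves four consecutive axes $\alpha_{i,k}$. On each of the two middle ones, it fixes the two points closest to the neighbouring axes, and these two points are far apart. So $g$ fixes two distinct lines pointwise. Since it preserves the orientation, $g=1$.\bull

\subsubsection{Proof of proposition \ref{cut}}

Let $\PP$ consist of the labels of paths in $D_0$, the powers of $t$, and the labels of the special edges. We take for the $\xi_p$ and $\zeta$ the elements given by lemma \ref{generic}, with $M$ large. Let $\Pi$ be a piece with $a=a(\Pi)\geq1$, and write $b=b(\Pi)$, $\chi_-=\chi_-(\Pi)$. By maximality, $\Pi$ contains no strip.

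\medskip\noindent{\bf Step 1:} {\em a triangulation.}
Merge each maximal run of plain corners into a single side. An entirely plain boundary component becomes one side with one vertex. Insert two more sides labelled 1, to exclude monogons and bigons. Now every side is a letter or has its label in $\PP$. Since $\Pi$ has at most $\chi_-+2$ boundary components, there are at most $2(a+b)+\chi_-+4$ sides. Triangulate $\Pi$ without adding vertices. The number of triangles is the number of sides minus $2\chi(\Pi)$, so it is some
$$T\leq6(\chi_-+a+b).$$
The vertices of the universal cover of $\Pi$ are mapped equivariantly to $\G$, hence to the orbit of $*$. We map each edge to the corresponding geodesic segment, possibly a point, and give it the induced length.

\medskip\noindent{\bf Step 2:} {\em trajectories.}
In a geodesic triangle, the three contact points of the inscribed circle divide the perimeter into three pairs of segments of equal length. For degenerate triangles, use Gromov products to define these points. We let each other point of the perimeter {\it jump} to the point of the paired segment which is at the same distance from the common vertex. At distance $s$ from the contact point, the length in $\yp$ of the jump is at most a universal constant times $e^{-s}$. Its integral over the perimeter is therefore bounded by a universal constant $C_0$.

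Start from an interior point $z$ of a side of $\Pi$. Jump across the adjacent triangle, then across the next one, and continue until the boundary or a contact point is reached. This process is reversible and preserves length along edges. By reversibility, at most $3T$ starting points lead to a contact point. They cut the sides into open intervals, on each of which all trajectories have the same itinerary.

The successive images of such an interval are disjoint in the disjoint union of the perimeters, which has finite length. So the itinerary is finite, and carries the interval isometrically into a side of $\Pi$. Because $\Pi$ is oriented, this map reverses the orientation of the boundary. If $\Delta(z)$ is the total length of the jumps of the trajectory of $z$, reversibility also gives $\int\Delta\leq C_0T$.

\medskip\noindent{\bf Step 3:} {\em if one of these intervals lies in a letter, its subset $\{\Delta\leq1\}$ has measure at most $L$.}
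Otherwise, the interval contains two points at distance more than $L$ where $\Delta\leq1$. Lift the band of trajectories to the universal cover. By convexity, the image of the segment between these two points lies in the 1-neighbourhood of the image of the side where the band ends.

By lemma \ref{generic}, this side is also a letter, and the two lifted sides have the same pair of endpoints in $\G$. Since $L>2$ and the band reverses the orientation, they are traversed in opposite directions. So they are letters $\xi$ and $\xi^{-1}$. A trajectory of the band is an embedded arc in $\Pi$ joining them. Thickening its union with the two sides, we obtain a rectangle, and each of its two proper arcs lifts to an arc joining two vertices with the same image in $\G$. This rectangle is a strip, a contradiction.

\medskip\noindent{\bf Final step.}
The letters of $\Pi$ have total length at least $aML$, and are cut into at most $a+3T$ intervals. Thus $aML\leq(a+3T)L+C_0T$. If $M\geq C_0$, then $L\geq C_0$, and we get
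$$(M-1)a\leq4T\leq24(\chi_-+a+b).$$
It suffices to take $M\geq\max(C_0,24K+25)$.\bull

\section{Configuration data and the fibre of a hyperbolic 3-manifold}\label{fibre}

From now on $f$ is an orientable pseudo-Anosov homeomorphism of $\Sigma$, and $G$ is the group of its mapping torus. We count the punctures among the singular points. We use the following standard properties \cite{flp}: periodic points are dense; there is no vertical saddle connection or closed vertical leaf; every long enough horizontal segment meets a given open vertical arc.

\subsection{The flat structure}

Let $\G$ and $F$ be the quotients of $G$ and $\pi_1(\Sigma)$ by the squares of the loops around the punctures. If $\Sigma$ is closed, then $\G=G$. The group $F$ is the group of a closed hyperbolic 2-orbifold. Thurston's theorem \cite{otal} applied to a finite cover, together with Mostow rigidity, shows that $\G$ is a cocompact lattice in $PSL(2,\mathbb C)$. We use the same notation for an element of $G$ and its image in $\G$.

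The universal cover $X$ of the 2-orbifold is a complete CAT(0) translation surface, homeomorphic to the plane. Its singular points have angle at least $4\pi$, and every point is at bounded distance from one of them. The flat coordinates define global functions $x,y:X\to\R$. An element $g\in\G$ acts affinely on $X$, with derivative ${\rm diag}(e^{\tau(g)},e^{-\tau(g)})$, where $\tau:\G\to\R$ is a homomorphism with kernel $F$. We also write $x:F\to\R$ for the period homomorphism of $dx$.

A {\it leaf} will mean a vertical line of $X$ without singular points. It is a complete geodesic, and divides $X$ into an open {\it left} side and an open {\it right} side. The vertical rays issued from a singular point divide $X$ into at least four {\it sectors}. Each sector lies to the left of both its boundary rays, or to the right of both.

Choose a nonsingular periodic point $o$ of $f$ as base point, and a lift to $X$, still denoted by $o$. A positive power of $f$ fixing $o$ determines an element $t\in G$ which fixes $o\in X$. We set $\phi(g)=tgt^{-1}$. We now write $f$ for this power and $\lambda=e^{\tau(t)}$ for its stretch factor, without changing $G$. This is harmless for our theorems, and we shall raise $t$ to a further power in a moment. Since $x\circ\phi=\lambda x$, the number $\lambda$ is an algebraic unit. In particular it is irrational.

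\subsection{Positive words}

Let $I\subset\Sigma$ be a small vertical arc centred at $o$, so that $f(I)\subset I$. The first return to $I$ of the horizontal flow is an exchange of finitely many intervals $I_1,\dots,I_m$. Closing up along $I$ the return path of a point of $I_i$, we obtain an element $s_i\in\pi_1(\Sigma,o)$. A {\it positive word} is a word in the $s_i$, without inverses. We write $\bar w\in\Z^m$ for the vector counting the occurrences of each $s_i$ in $w$.

After slightly tilting its two vertical parts, $s_i$ is represented by a polygonal loop which misses the singular points, and along which $x$ increases strictly. A positive word $p$ thus defines a {\it positive path} from $o$ to $po$ in $X$. Such a path can be parametrised by $x$, has uniformly bounded slope, and crosses leaves only from left to right. A nonempty positive word has $x(p)>0$, and so is nontrivial in $\G$.

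The image under $f$ of a generic return path is a horizontal segment with endpoints in $I$, hence a concatenation of return paths. This expresses each $\phi(s_i)$ as a positive word. Having raised $t$ to a large power, we may assume each of these words contains all the $s_j$. We fix these expressions, and regard $\phi$ as a substitution. Then $\overline{\phi(w)}=A\bar w$, for a matrix $A$ with positive integer entries.

The numbers $x(s_i)$ form a positive left eigenvector of $A$, so $\lambda$ is its Perron eigenvalue. Let $\nu$ be a positive right eigenvector with coordinates in $\Q(\lambda)$. Let $\Theta$ be the minimal polynomial of $\lambda$, let $d\geq2$ be its degree, and let $E=\ker\Theta(A)\subset\R^m$. Write $E=E^s\oplus E^u$, according to whether the eigenvalues have modulus $<1$ or $\geq1$.

A homomorphism $\eta:F\to\R$ is {\it contracting} if $\eta\circ\phi^k\to0$. The convergence is then exponential. For $v\in\R^m$ we put $\eta(v)=\sum v_i\eta(s_i)$.

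\begin{lemma}\label{linear}
\begin{itemize}
\item[$(i)$] $E$ has dimension $d$. It has no nonzero proper rational subspace invariant under $A$, and no proper rational subspace containing $\nu$.
\item[$(ii)$] For $v\in E$, the chain $\sum v_is_i$ is null-homologous in $G$.
\item[$(iii)$] $E^s\neq0$, and every linear form on $E$ vanishing on $E^u$ is induced by a contracting homomorphism. If $\lambda$ is a Pisot number, then $E^u=\R\nu$.
\end{itemize}
\end{lemma}

\preu The Perron eigenvalue is simple, so the characteristic polynomial of $A$ on $E$ is the irreducible polynomial $\Theta$. The smallest rational subspace containing the eigenvector $\nu$ is invariant. This proves $(i)$.

The elements $s_i$ and $\phi(s_i)$ are conjugate in $G$, and $E=(A-1)E$. This proves $(ii)$.

The unit $\lambda$ has a conjugate of modulus less than 1, so $E^s\neq0$. The map $E\to H_1(F;\R)$ is rational and intertwines $A$ with $\phi$. It is nonzero since $x(\nu)>0$, hence injective by $(i)$. Decompose $H_1(F;\R)=H^s\oplus H^u$ as we did for $E$. Extend the given form arbitrarily from $E^s$ to $H^s$, and by zero on $H^u$. The result is contracting. The last assertion is the definition of a Pisot number.\bull

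Let $D_0$ be the configuration data with one vertex, called $0$, and $m$ loops labelled $s_1,\dots,s_m$. Its paths are the positive words. We need two properties of them.

\begin{proposition}\label{quasi}
Let $\eta$ be contracting. There is a homogeneous quasimorphism $q$ on $\G$ such that $q(t)=0$, and $q(p)\geq|\eta(p)|$ for every positive word $p$.
\end{proposition}

\begin{proposition}\label{avoid}
The set formed by the positive words and the powers of $t$ avoids a loxodromic element of $\G$.
\end{proposition}

\subsection{Proof of proposition \ref{quasi}}

\subsubsection{Counting gates}
For a point $P$ and a leaf $\ell$, write $P<\ell$ or $\ell<P$ when $P$ is on the left or on the right of $\ell$. For two leaves, write $\ell<\ell'$ if $\ell'$ is on the right of $\ell$ and $\ell$ is on the left of $\ell'$. Such a pair is a {\it gate} if no nonsingular horizontal segment meets both leaves. These notions are invariant under $\G$.

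The leaves $\ell$ with $P<\ell<Q$ are totally ordered. Let $c(P;Q)$ be the supremum of the $k$ for which there are gates $(\ell_i,\ell_i')$ with
$$P<\ell_1<\ell_1'<\dots<\ell_k<\ell_k'<Q .$$
Define $c(P;Q,R)$ in the same way, requiring in addition that $R$ be on the right of all these leaves. Define $c(P,R;Q)$ by requiring $R$ to be on their left.

Among the leaves between $P$ and $Q$, those with $R$ on their right come first, at most one contains $R$, and those with $R$ on their left come last. Therefore
\begin{equation}\label{tripod}
c(P;Q,R)+c(P,R;Q)\leq c(P;Q)\leq c(P;Q,R)+c(P,R;Q)+1 .
\end{equation}
In particular $c(P;Q)\leq c(P;R)+c(R;Q)+1$. Moreover, $c$ vanishes on two points of an open nonsingular rectangle with horizontal and vertical sides. So $c$ is finite on pairs of nonsingular points.

Set $q_0(P,Q)=c(P;Q)-c(Q;P)$. When we substitute (\ref{tripod}) in $q_0(P,Q)+q_0(Q,R)+q_0(R,P)$, each three point term appears once with each sign. This sum is thus at most 3 in absolute value. Hence
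$$q_1(g)=\lim_{n\to\infty}\tfrac1n\,q_0(o,g^no)$$
is a homogeneous quasimorphism on $\G$. Since $to=o$, we have $q_1(t)=0$. For a positive word $p$ we have $c(po;o)=0$. It remains to bound $c(o;po)$ from below.

\subsubsection{Producing gates}
For $P\in X$, choose $n(P)\in F$ such that $n(P)o$ is at uniformly bounded distance from $P$. Put $\hat\eta(P)=\eta(n(P))$. Then $|\hat\eta(P)-\hat\eta(Q)|$ is bounded in terms of the distance from $P$ to $Q$.

\begin{lemma}\label{bounded}
$|\hat\eta(P)-\hat\eta(Q)|$ is uniformly bounded when $P$ and $Q$ lie on a horizontal segment.
\end{lemma}

\preu Let $n_j=n(t^{-j}P)$ and $n'_j=n(t^{-j}Q)$. The points $n_jo$ and $\phi(n_{j+1})o=tn_{j+1}o$ are both at bounded distance from $t^{-j}P$. So $n_j^{-1}\phi(n_{j+1})$ belongs to a fixed finite subset of $F$. As $\eta$ is contracting, there are uniform constants $C$ and $\theta<1$ with
$$|\eta(\phi^{j+1}(n_{j+1}))-\eta(\phi^j(n_j))|\leq C\theta^j .$$
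Hence $\hat\eta(P)-\eta(\phi^k(n_k))$ is bounded independently of $P$ and $k$, and likewise for $Q$. For $k$ large, the distance from $t^{-k}P$ to $t^{-k}Q$ is at most 1. Then $n_k^{-1}n_k'$ belongs to a fixed finite set, and $\eta(\phi^k(n_k))-\eta(\phi^k(n'_k))$ is bounded as well.\bull

\begin{lemma}\label{gate}
There is a constant $C_1$ with the following property. Suppose a positive path crosses a leaf $\ell$ at $P$, and later a leaf $\ell'$ at $Q$. If $|\hat\eta(P)-\hat\eta(Q)|>C_1$, then $(\ell,\ell')$ is a gate.
\end{lemma}

\preu We have $\ell<\ell'$. Assume a nonsingular horizontal segment $H$ joins $\ell$ to $\ell'$. Parametrise both $H$ and the part $\gamma$ of the path between $P$ and $Q$ by $x\in[x_0,x_1]$.

We claim that, for all $x$, the points $\gamma(x)$ and $H(x)$ are joined by a nonsingular vertical segment $V_x$, possibly reduced to a point. This is true at $x_0$, and it is an open condition. At a first value where it fails, the limit of the $V_x$ contains a singular point $O$ in its interior, and its two halves make an angle $\pi$ on the left. This value is less than $x_1$, because $\ell'$ is nonsingular. Since the total angle at $O$ is at least $4\pi$, the paths $\gamma$ and $H$ then enter two different sectors of $O$. They cannot leave them, since $x$ increases. But $\ell'$ meets both paths and lies in a single sector. This contradiction proves the claim.

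There is a number $L_0$ such that no Euclidean square of side $L_0$ immerses isometrically in $X$ away from the singular points. If $x_1-x_0<L_0$, then $P$ and $Q$ are at bounded distance. Otherwise $V_{x_0}$ and $V_{x_1}$ have bounded length: if one of them were long, the $V_x$ would sweep out such a square, because $\gamma$ has bounded slope. In this second case we apply lemma \ref{bounded} to the endpoints of $H$. In both cases $|\hat\eta(P)-\hat\eta(Q)|$ is bounded.\bull

Along the positive path of $p$, the function $\hat\eta$ changes by $\eta(p)$ up to a bounded error, and it changes by a bounded amount on each unit interval. All but countably many points of the path lie on leaves. So, for some uniform $C_2$, the path contains at least $|\eta(p)|/C_2-C_2$ disjoint subarcs to which lemma \ref{gate} applies. This gives $q_0(o,po)\geq|\eta(p)|/C_2-C_2$. We apply this inequality to the positive words $p^n$, and see that $q=C_2q_1$ has the required properties.\bull

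\subsection{Proof of proposition \ref{avoid}}

Following J.~Cannon and W.~Thurston \cite{ct}, equip $Y=X\times\R$ with the length metric given by $e^{-2z}dx^2+e^{2z}dy^2+dz^2$. The action $g(P,z)=(gP,z+\tau(g))$ of $\G$ is isometric, proper and cocompact. By the Morse lemma, we may check the avoidance property with geodesics of $Y$ and the base point $*=(o,0)$.

Let $\ell$ be a leaf. Send $(P,z)$ to $(P',z)$, where $P'$ is the point of $\ell$ with $y(P')=y(P)$. This retraction does not increase lengths, and strictly shortens every path along which $x$ is not constant. As $\ell$ is a component of a level set of $x$, a geodesic meets $\ell\times\R$ in a connected set. So, if a geodesic from $*$ to $p*$ passes from the right of $\ell$ to its left, then $po<\ell<o$. This never happens when $p$ is a positive word or a power of $t$.

Let $h\in[F,F]$ have infinite order. It is loxodromic, and $x(h)=0$. Let $\alpha$ be an axis of $h$ in the CAT(0) space $X$. It is not vertical. So it contains a straight segment along which $x$ increases, and another along which $x$ decreases.

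Consider one of these segments, and two nearby leaves $\ell$ and $\tilde\ell$ crossing it. By convexity each of them meets $\alpha$ only once, and separates its two ends. The translates under $\langle h\rangle$ of the region between $\ell$ and $\tilde\ell$ are pairwise disjoint, and a path crossing one of them has length at least $|x(\ell)-x(\tilde\ell)|>0$. Therefore, if $B\subset X$ is bounded, the leaf $h^j\ell$ separates $B$ from $h^nB$ as soon as $j$ and $n-j$ are large. Using both segments we find, for $n$ large, one leaf with $B$ on its left and $h^nB$ on its right, and another with the sides exchanged.

Take for $B$ the projection to $X$ of the ball of radius $r$ about $*$. A path which passes within $r$ of $g*$ and of $gh^n*$, in either order, must then cross some leaf from right to left. We have seen that the geodesics under consideration do not.\bull

\section{Euler characteristic and configuration data}\label{prices}

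Let $\eta$ be a contracting homomorphism. Let $w_1,\dots,w_J$, with $J\geq0$, be positive words such that
\begin{equation}\label{normal}
\eta(\phi(w_j))-\eta(w_j)=1 .
\end{equation}
Let $N$ be a large integer.

\subsection{Exchangers}

We build $D$ from $D_0$ by attaching one {\it exchanger} for each word $w=w_j$. It has new vertices $p_i$, for $i\in\Z/2N\Z$, and $p'$. Write $\epsilon_i\in\{0,1\}$ for the parity of $i$. The following table lists the edges of the exchanger, with their labels and their {\it prices} $\kappa$.
$$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
\hbox{edge}&\hbox{endpoints}&\hbox{label}&\hbox{price}\\ \hline
{\sf a}_i&0\to p_i&t^{\epsilon_i}&\frac13-\frac{\epsilon_i}{2N}\\
{\sf r}_i&p_i\to p_{i+1}&1&\frac1{2N}\\
{\sf b}_i&p_i\to p'&w^{-\epsilon_i}&\frac13-\frac{\epsilon_i(2\eta(w)+1)}{2N}\\
{\sf c}_i&p'\to0&t^{-\epsilon_i}&\frac13
\end{array}
$$
These are the special edges. We call ${\sf a}_i$, ${\sf b}_i$ and ${\sf c}_i$ {\it heavy}. The loop $s_i$ of $D_0$ has price $\eta(s_i)/N$, and the edges of $D_\pm$ have price 0. We extend $\kappa$ additively to paths, flows and boundaries of pieces.

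Each exchanger carries the following cycles, which are trivial in $G$:
$$\rho={\sf r}_0{\sf r}_1\cdots{\sf r}_{2N-1},\qquad
\alpha_i={\sf a}_i{\sf b}_i{\sf c}_i\,\phi(w)^{\epsilon_i},\qquad
\beta_i={\sf a}_i{\sf r}_i{\sf b}_{i+1}{\sf c}_i\,w^{1-\epsilon_i}.$$
For $u\in[0,1]$, consider the measure
$$\mu^w_u=(1-u)\Big(\delta_\rho+\sum_i\delta_{\alpha_i}\Big)+u\sum_i\delta_{\beta_i}.$$
Its mass is $2N+1-u$. Its marginal is 1 on each edge of the exchanger, and $N\big((1-u)A\bar w+u\bar w\big)$ on $D_0$. In other words, one may replace $N$ copies of $\phi(w)$ by $N$ copies of $w$, at the cost of one disc.

\begin{lemma}\label{short}
The cycles $\rho$, $\alpha_i$ and $\beta_i$ have price 1. Every cycle of $W$ which is trivial in $\G$, and has fewer than six heavy edges, has price at least 1.
\end{lemma}

\preu A trivial cycle lies in $D$, and its number of heavy edges is a multiple of 3. If it has none, it is a power of some $\rho$, because nonempty positive words are nontrivial. The price of $\rho$ is 1.

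If it has three, it consists of an edge ${\sf a}_i$, then $n\geq0$ edges of type $\sf r$, the edge ${\sf b}_{i+n}$, an edge ${\sf c}_{i'}$, and a positive word $p$. Put $k=\epsilon_i$ and $l=\epsilon_{i+n}$. Applying $\tau$ to the label gives $\epsilon_{i'}=k$. Hence $p=\phi^k(w)^l$ in $F$, and $\eta(p)=l(\eta(w)+k)$ by (\ref{normal}). The price is
$$1+\frac{n-k-l+2kl}{2N}=1+\frac{n-|k-l|}{2N}.$$
Since $n\equiv k-l$ modulo 2, this is at least 1. Equality holds when $n\leq1$.\bull

\subsection{The lower bound}

By proposition \ref{avoid}, we may apply proposition \ref{cut} to $D_0\subset D$, with $K=4N$. We choose the letters in $\G$ accordingly, and lift them to $G$.

\begin{proposition}\label{lower}
There is a number $N_0$, depending only on $\eta$ and the $w_j$, such that the following holds for $N\geq N_0$. If $v$ is a nonzero flow and $S$ is a surface of content $v$, then
$$-\chi(S)\geq2|v|-\kappa(v)>0 .$$
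\end{proposition}

\preu We push $S$ to $\G$ and cut it into pieces. For a piece $\Pi$, we write $\chi$, $\chi_-$, $a$ and $b$ as in section \ref{model}, and $b'$ for the number of heavy corners. Let $\eta(\Pi)$ be the sum of $\eta$ over the corners of $\Pi$ which belong to $D_0$.

Let $q$ be given by proposition \ref{quasi}, and let $Q(\Pi)$ be the sum of $q$ over the letters of $\Pi$. Since $v$ is a flow, each letter occurs on $\partial S$ as often as its inverse. This remains true after the strips are removed, so $\sum_\Pi Q(\Pi)=0$. In view of (\ref{euler}), the first inequality will follow if we show that every piece satisfies
$$\Phi(\Pi):=-\chi-\frac a2+\kappa(\partial\Pi)-\frac{Q(\Pi)}N\geq0 .$$

Let us estimate $q(\partial\Pi)$. A boundary component without letters or heavy corners is labelled by a positive word, or by a power of $t$, possibly trivial. The labels of the other components are products of letters, heavy labels and labels of maximal plain runs. Each such run is preceded by a letter or a heavy corner, so there are at most $2(a+b')$ factors in all. A plain run lies in $D_0$, where $q\geq|\eta|$, or in $D_\pm$, where $q=0$. Together with \ref{facts}$(c)$, this gives
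$$|\eta(\Pi)|+Q(\Pi)\leq C(\chi_-+a+b').$$
Here $C$ depends only on the defect of $q$ and on the $q(w_j)$. It depends neither on $N$ nor on the choice of the letters.

We choose $N_0\geq\max(3,12C)$ so large that, for $N\geq N_0$, all prices are at most 1 and heavy edges have price at least $1/4$. The first condition gives $2|v|-\kappa(v)>0$. The second, with the previous estimate, gives
\begin{equation}\label{piece}
\Phi(\Pi)\geq-\chi-\frac{\chi_-}{12}-\frac{7a}{12}+\frac{b'}6+\frac{b-b'}{2N}.
\end{equation}
There are three cases.
\begin{itemize}
\item[-] Suppose $a\geq1$. Then $-\chi\geq\chi_--a$, so (\ref{piece}) gives $\Phi(\Pi)\geq(\chi_-+b)/2N-2a$. This is nonnegative by proposition \ref{cut}.
\item[-] Suppose $a=0$ and $\Pi$ is not a disc. Then $-\chi=\chi_-$, and the right hand side of (\ref{piece}) is nonnegative.
\item[-] Suppose $a=0$ and $\Pi$ is a disc. Its boundary is a trivial cycle of $W$, and $\Phi(\Pi)=\kappa(\partial\Pi)-1$. We conclude by (\ref{piece}) if $b'\geq6$, and by lemma \ref{short} otherwise.\bull
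\end{itemize}

\begin{coro}\label{bound}
Let $N\geq N_0$ and let $v$ be a nonzero flow. A product of blocks of content $v$ is nontrivial in $G$. A null-homologous chain $c$ of content $v$ satisfies
$$\scl(c)\geq|v|-\tfrac12\kappa(v).$$
\end{coro}

\preu By the proposition, no disc has content $v$. The surfaces of \ref{facts}$(b)$ have content $nv$, and $\chi_-\geq-\chi$.\bull

\section{Conclusion}\label{conclu}

We now compare proposition \ref{glue} with corollary \ref{bound}. Since $E$ is rational and contains the positive vector $\nu$, there is a nonempty positive word $w$ with $\bar w\in E$. By lemma \ref{linear}$(ii)$ it is null-homologous, and $\scl(\phi^k(w))=\scl(w)$ for all $k$. By the Perron--Frobenius theorem, the vectors
$$\nu_k=\lambda^{-k}A^k\bar w$$
converge to a positive multiple $\nu_\infty$ of $\nu$.

\subsection{Proof of theorem \ref{main}}

Assume $\lambda$ is a Pisot number. Let $J=d-1$. For $1\leq j\leq J$, put $w_j=\phi^j(w)$ and $z_j=A\bar w_j-\bar w_j$. By lemma \ref{linear}$(i)$, the $z_j$ are independent and their span does not contain $\nu$. So $(\nu,z_1,\dots,z_J)$ is a basis of $E$. By lemma \ref{linear}$(iii)$, there is a contracting $\eta$ with
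$$\eta(\nu)=0,\qquad\eta(z_1)=\dots=\eta(z_J)=1 .$$
In particular (\ref{normal}) holds.

Every nonempty open cone of $E$ contains an integer point. We may therefore choose $z_0\in E\cap\Z^m$ of the form
$$z_0=s\,\nu_\infty-\sum_{j=1}^J y_jz_j,\qquad s>0,\quad y_j>0 .$$
The $y_j$ belong to $\Q(\lambda)$, and so does $\eta(z_0)=-\sum y_j$. {\it This number is irrational.} Indeed, $(z_0,\dots,z_J)$ is a rational basis of $E$. If $\eta(z_0)$ were rational, the kernel of $\eta$ in $E$ would be a proper rational subspace containing $\nu$.

Fix $N\geq N_0$ larger than all the $y_j$, and take $D$ and the letters as in section \ref{prices}. Let $v$ be equal to 1 on all special edges, and on $D_0$ to
$$z_0+N\sum_jA\bar w_j=s\,\nu_\infty+\sum_j\big((N-y_j)A\bar w_j+y_j\bar w_j\big).$$
The left hand side is integral and the right hand side is positive, so $v$ is a flow. Our element is
$$g=\prod_e\omega_e^{\,v_e},$$
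the product being taken in any order. It is nontrivial by corollary \ref{bound}. The flow $v$ is the sum of $z_0$ and of the marginals of the measures $\mu_0^{w_j}$. By lemma \ref{short},
$$\kappa(v)=J(2N+1)+\frac{\eta(z_0)}N .$$

For $k$ large, $(\nu_k,z_1,\dots,z_J)$ is a basis of $E$, and we can write
$$z_0=\theta_k\,A^k\bar w-\sum_jy_{j,k}\,z_j$$
with rational coefficients. We have $\lambda^k\theta_k\to s$ and $y_{j,k}\to y_j$. So, for $k$ large, $\theta_k>0$ and $0<y_{j,k}<N$. Then
$$\mu_k=\theta_k\,\delta_{\phi^k(w)}+\sum_j\mu^{w_j}_{y_{j,k}/N}$$
is a measured configuration data with marginal $v$. Its only nontrivial cycle is $\phi^k(w)$. By proposition \ref{glue}, $g$ is null-homologous and
$$\scl(g)\leq|v|-\frac12\Big(J(2N+1)-\frac1N\sum_jy_{j,k}\Big)+\theta_k\scl(w).$$
As $k\to\infty$, we have $\theta_k\to0$, and the right hand side tends to $|v|-\kappa(v)/2$. Corollary \ref{bound} is the opposite inequality. Hence
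$$\scl(g)=|v|-\frac{J(2N+1)}2-\frac{\eta(z_0)}{2N}\ \in\ \Q(\lambda)\setminus\Q .$$
A positive power of $g$ belongs to $[G,G]$, and its stable commutator length is a positive integer multiple of this number.\bull

\subsection{Proof of theorem \ref{second}}

By lemma \ref{linear}$(iii)$, there is a contracting $\eta$ which does not vanish on $E$. Take $J=0$, so that $D=D_0$. Take $N$ large enough for both $\eta$ and $-\eta$, and use the same letters for both. Let $\omega_1,\dots,\omega_m$ be the blocks of the loops of $D_0$. They are nontrivial, and $\omega_i$ is homologous to $s_i$. So, for $v\in E$, the chain $c(v)=\sum v_i\omega_i$ is null-homologous.

Corollary \ref{bound}, applied to $\eta$ and $-\eta$, gives
$$\scl(c(v))\geq|v|+\frac{|\eta(v)|}{2N}$$
for all nonnegative integer vectors $v\in E$. By homogeneity and continuity, this holds for all nonnegative $v\in E$.

Proposition \ref{glue}, applied to the Dirac measure at $\phi^k(w)$, gives $\scl(c(\nu_k))\leq|\nu_k|+\lambda^{-k}\scl(w)$. Passing to the limit, we see that the cone
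$$Z=\{v\in E\ :\ v\geq0,\ \scl(c(v))\leq|v|\}$$
contains $\nu$. By the previous inequality, it is contained in $\ker\eta$. If $\scl$ were piecewise rational linear, $Z$ would be a rational polyhedral cone. Its span would then be a proper rational subspace of $E$ containing $\nu$, which contradicts lemma \ref{linear}$(i)$.\bull

\end{document}
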